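\documentclass[12pt]{article}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\ind{\mathbf 1}
\def\eps{\epsilon}

\begin{document}

\title{Quenched size exponent for a polymer with Coulomb repulsion.}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider a polymer in $\R^d$ carrying frozen random charges of one sign,
which repel through a potential decaying as $|x|^{-\alpha}$.
For $2\le\alpha\le 4$ and $\alpha<d-1$, we prove that at every temperature a
chain of $n$ monomers has size $n^{2/\alpha+o(1)}$.
We also find the cost of folding the chain, and that of stretching it.
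For the Coulomb potential, this confirms a 1977 prediction of Pfeuty, Velasco and
de Gennes: in dimension five the exponent is $2/3$, and not Flory's $3/5$.
\end{abstract}

{\em Running head}: Size of a Coulomb polymer.

\section{Introduction}

In this paper, we find the size of a polymer whose monomers carry frozen charges
and repel each other at long range. The model has two ingredients.
\begin{itemize}
\item[(i)] Monomer $i$ sits at $S(i)=X(1)+\dots+X(i)\in\R^d$, and $S(0)=0$.
Under $\P$ the steps are i.i.d.\ and not almost surely zero. Their law is invariant
under the orthogonal group, and $\E[e^{\lambda|X(1)|}]<\infty$ for some $\lambda>0$.
Gaussian steps and uniform steps of unit length are the usual examples.
\item[(ii)] Monomer $i$ has charge $\eta(i)\in[0,1]$. Under $Q$ the charges are
i.i.d.\ and not almost surely zero. The case $\eta\equiv1$ is included.
\end{itemize}
The energy of the first $n$ monomers is
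\begin{equation}\label{energy}
H_n=\sum_{1\le i<j\le n}\eta(i)\eta(j)\,V\big(S(j)-S(i)\big),
\qquad V(x)=\min(1,|x|^{-\alpha}).
\end{equation}
The Coulomb potential corresponds to $\alpha=d-2$. For fixed charges and $\beta>0$,
the {\it quenched} Gibbs measure is
\begin{equation}\label{gibbs}
dP_{n,\beta}=\frac{e^{-\beta H_n}\,d\P}{Z_n},\qquad Z_n=\E\big[e^{-\beta H_n}\big].
\end{equation}
We are interested in the end-to-end distance $|S(n)|$, and in the diameter
$D_n=\max_{0\le i,j\le n}|S(j)-S(i)|$.

Our starting point is the work of Asselah \cite{A} on centered charges that interact
only when they share a site. He estimates the annealed lower tails of the energy, and
deduces the temperature-scale at which the polymer folds. He also points out that the
physical question concerns the quenched Gibbs measure, for which Kantor and Kardar
\cite{KK} had proposed a critical dimension and an end-to-end exponent by dimensional
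analysis. Later work on the on-site model treats the annealed measure \cite{CHPP,BHP},
the attractive regime \cite{HKW}, and a directed version \cite{Po}.

We take up the question of the exponent for the unscreened repulsion, with charges of
one sign. This is the {\it polyelectrolyte} of de Gennes, Pincus, Velasco and Brochard
\cite{GPVB}, and here the two standard heuristics disagree. For the Coulomb potential
and $4<d<6$, Flory's argument gives a size $n^{3/d}$, whereas Pfeuty, Velasco and
de Gennes \cite{PVG} predicted $n^{2/(d-2)}$. For a general power $2<\alpha<4$, the
value $n^{2/\alpha}$ was obtained by Bouchaud, M\'ezard, Parisi and Yedidia \cite{BMPY}
within a variational approximation; see also Marinari and Parisi \cite{MP}.

The closest mathematical work we know is that of Mueller and Li \cite{ML}. They show
that a Brownian path in $\R^3$ with Coulomb repulsion has a radius of gyration which is
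linear in its length, up to logarithms. To our knowledge, the exponent had not been
determined for any $\alpha$ strictly between $2$ and $4$, where the chain is neither
a rod nor a random walk, even for constant charges.

\paragraph{Heuristics.}
A chain of size $R$ pays an entropy $R^2/n$, and its distant pairs have an energy
$n^2/R^\alpha$. Flory's argument balances the two, and gives $R=n^{3/(\alpha+2)}$.
It overlooks that the chain is already swollen at shorter scales, which makes it much
easier to extend than a random walk.

Let $R(m)$ be the size of $m$ consecutive monomers. Two adjacent pieces of length $m$
have a mutual energy, at their own scale, of order
\[
g(m)=\frac{m^2}{R(m)^\alpha}.
\]
If $g(m)$ is large, it pays to align the pieces. Then $R(2m)\approx2R(m)$, and $g$ is
multiplied by $2^{2-\alpha}$. If $g(m)$ is small, the pieces point in independent
directions. Then $R(2m)\approx\sqrt2R(m)$, and $g$ is multiplied by $2^{2-\alpha/2}$.
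For $2<\alpha<4$, both mechanisms drive $g$ towards order one, that is
$R(m)\approx m^{2/\alpha}$.

The difficulty is that turning one piece relative to the other disturbs all the
smaller scales around their junction, where the interaction is not weak. We make
each mechanism rigorous with a move under which no pair of monomers gets noticeably
more expensive. No small parameter is needed.

\begin{theorem}\label{theo-size}
Assume $2\le\alpha\le4$, $\alpha<d-1$ and $\beta>0$, and set $\nu=2/\alpha$.
For $Q$-almost every sequence of charges, and every $\eps>0$,
\begin{equation}\label{size}
\lim_{n\to\infty}P_{n,\beta}\big(n^{\nu-\eps}\le|S(n)|\le D_n\le n^{\nu+\eps}\big)=1,
\quad\text{and}\quad E_{n,\beta}\big[|S(n)|^2\big]=n^{2\nu+o(1)}.
\end{equation}
The same exponent governs the smaller scales. There is $c>0$ such that, for $n$ large,
with $P_{n,\beta}$-probability at least $1-\exp(-n^c)$,
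\begin{equation}\label{allscales}
|S(j)-S(i)|\le n^\eps|j-i|^{\nu}
\quad\text{and}\quad
\sum_{k=1}^n\eta(k)\ind\{|S(k)-x|\le r\}\le n^\eps r^{1/\nu}
\end{equation}
for all $0\le i,j\le n$, $x\in\R^d$ and $r\ge1$.
\end{theorem}

Next, we give the cost of {\it folding} the chain below its natural size, and the cost
of {\it stretching} it.

\begin{theorem}\label{theo-tails}
Under the same assumptions, for $Q$-almost every sequence of charges,
\begin{align}
P_{n,\beta}(D_n\le n^\xi)&=\exp\big(-n^{2-\alpha\xi+o(1)}\big)
&&\text{for }0<\xi<\nu,\label{fold}\\
P_{n,\beta}(D_n\ge n^\xi)&=\exp\big(-n^{\frac{\xi-\nu}{1-\nu}+o(1)}\big)
&&\text{for }\nu<\xi<1.\label{stretch}
\end{align}
In \eqref{stretch}, one may replace $D_n$ by $|S(n)|$.
\end{theorem}

The exponent in \eqref{stretch} is the one given by the scaling arguments of Fisher
\cite{F} and Pincus \cite{Pi}.

\begin{remark}
The results have three limitations. First, the charges have one sign. This is used
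each time we discard an interaction, so that the centered charges of \cite{A,KK} are
not covered. Second, we need $|x|^{-\alpha}$ to be integrable on a sphere, whence
$\alpha<d-1$. This includes the Coulomb potential, but leaves out $2\le\alpha<3$ in
dimension three. Third, we obtain exponents only. For $2<\alpha<4$ one expects that
the factors $n^{o(1)}$ in \eqref{size} can be replaced by constants.
\end{remark}

As an application, we list the exponent of the Coulomb chain in every dimension
above three.

\begin{proposition}\label{prop-coulomb}
Assume that the steps are standard Gaussian, $d\ge4$, $\alpha=d-2$ and $\beta>0$.
For $Q$-almost every sequence of charges, \eqref{size} holds with
\[
\nu=1\ \text{ if }d=4,\qquad \nu=\frac23\ \text{ if }d=5,\qquad
\nu=\frac12\ \text{ if }d\ge6.
\]
\end{proposition}

Section~\ref{sec-prel} contains the two main tools: a bound on the stiffness of a
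junction (Corollary~\ref{cor-hinge}), and the fact that cutting the chain changes the
logarithm of the partition function by only $n^{o(1)}$ (Proposition~\ref{prop-cut}).
Section~\ref{sec-upper} bounds from above the probability of atypical sizes, which
proves Theorem~\ref{theo-size} and half of Theorem~\ref{theo-tails}. The matching lower
bounds are in Section~\ref{sec-lower}. Proposition~\ref{prop-coulomb} is proved in
Section~\ref{sec-coulomb}.

\section{Preliminaries}\label{sec-prel}

In Sections~\ref{sec-prel} and \ref{sec-upper} we only assume $2\le\alpha<d-1$, and we
set $\nu=\max(2/\alpha,1/2)$. Let $\bar\eta$ be half the mean charge. By Hoeffding's
inequality and the Borel--Cantelli lemma, $Q$-almost surely, for $n$ large,
\begin{equation}\label{charge}
\sum_{u<i\le v}\eta(i)\ge\bar\eta\,(v-u)
\quad\text{whenever}\quad 0\le u<v\le n\ \text{ and }\ v-u\ge\log^2n.
\end{equation}
We fix a sequence in $[0,1]$ satisfying \eqref{charge}. Nothing else is needed about
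the charges.

The integer $n$ is always large. Positive constants $c,C$ may depend on
$d,\alpha,\beta,\bar\eta$ and the law of the steps. In a bound of the form $n^{-c}$ or
$\exp(-n^c)$, the constant $c$ may also depend on the exponents fixed in the statement.
We write $x\preceq y$ when, for each $\delta>0$, we have $x\le n^\delta y$ for $n$ large,
uniformly in the intervals and lengths involved.

\subsection{Random rotations}

Let $dO$ be the Haar probability on $SO(d)$. Since $Oy$ is uniform on a sphere,
\begin{equation}\label{cap}
\int\ind\{|x+Oy|\le s\}\,dO\le C(s/|y|)^{d-1}\qquad\text{for all }s>0.
\end{equation}
We integrate this in $s$, using $\alpha<d-1$. Since $|x+Oy|=|O^{-1}x+y|$ and $V\le1$,
we get
\begin{equation}\label{sphere}
\int V(x+Oy)\,dO\le C\max(1,|x|,|y|)^{-\alpha}.
\end{equation}

The next lemma gives a random rotation which hardly raises the mean energy of any
pair, however close. It is modelled on the classical fact that Riesz kernels are
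superharmonic for stable processes of small index \cite{L}.

\begin{lemma}\label{lem-smooth}
For each $\eps\in(0,1/2]$ there is a probability density $p\le\eps^{-C}$ on $SO(d)$
such that
\[
\int V(x+Oy)\,p(O)\,dO\le(1+\eps)V(x+y)\qquad\text{for all }x,y\in\R^d.
\]
\end{lemma}

\begin{proof}
For $0<\theta\le1$, let $O_\theta$ be uniform on $\{O:\|O-\mathrm{Id}\|\le\theta\}$,
where $\|\cdot\|$ is the operator norm. This set has measure at least
$c\theta^{d(d-1)/2}$. For unit vectors $e,e'$, the set $\{O:Oe=e'\}$ is a coset of
$SO(d-1)$. It meets the support of $O_\theta$ in a set of diameter at most $2\theta$,
hence of relative measure at most $C\theta^{(d-1)(d-2)/2}$. So $O_\theta e$ has a density
at most $C\theta^{-(d-1)}$ on the sphere, and \eqref{cap} holds for $O_\theta$ with
$\theta|y|$ in place of $|y|$. Therefore
\begin{equation}\label{smallrot}
E\big[V(x+O_\theta y)\big]\le C(\theta|y|)^{-\alpha}.
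\end{equation}

If $|x+y|\le1$ or $y=0$, any density satisfies the required inequality. Otherwise, put
\[
\rho=\frac{|x+y|}{|y|},\qquad
\Delta(\theta)=\frac{E[V(x+O_\theta y)]}{V(x+y)}-1 .
\]
By \eqref{smallrot}, $\Delta(\theta)\le C(\rho/\theta)^\alpha-1$. By the triangle
inequality, $\Delta(\theta)\le(1-\theta/\rho)^{-\alpha}-1$ when $\theta\le\rho/2$.
Hence there is $A=A(d,\alpha)\ge1$ such that
\[
\Delta(\theta)\le A\theta/\rho\ \text{ for all }\theta,
\qquad\text{and}\qquad
\Delta(\theta)\le-1/2\ \text{ for }\theta\ge\theta_1:=A\rho.
\]
Set $\sigma=1/(4A^2)$, so that $A^2/(1-\sigma)\le1/(2\sigma)$, and define $\theta_0$ by
$\theta_0^{-\sigma}=1+1/\eps$. We claim that
\[
\int_{\theta_0}^1\Delta(\theta)\,\theta^{-1-\sigma}d\theta\le\frac1{2\sigma}.
\]
If $\theta_1\le\theta_0$, the integral is negative. If $\theta_1\ge1$, it is at most
$A^2/(1-\sigma)$. In the remaining case it is at most
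\[
\frac{A^2}{1-\sigma}\,\theta_1^{-\sigma}-\frac{\theta_1^{-\sigma}-1}{2\sigma}
\le\frac1{2\sigma}.
\]
This proves the claim. Now draw $\theta\in[\theta_0,1]$ with density
$\sigma\eps\,\theta^{-1-\sigma}$, and let $p$ be the density of $O_\theta$. It does not
depend on $x,y$. The mean of $\Delta$ is at most $\eps/2$, and
$p\le C\theta_0^{-d(d-1)/2}\le\eps^{-C}$.
\end{proof}

It follows that two rigid charged bodies joined at a point cannot lock into one
relative orientation.

\begin{corollary}\label{cor-hinge}
Let $W(O)=\sum_k w_kV(x_k+Oy_k)$ be a finite sum with $w_k\ge0$. Then
\[
\sup_O\ \frac{e^{-W(O)}}{\int e^{-W(O')}dO'}\le(2+\min W)^C.
\]
\end{corollary}

\begin{proof}
Let $O_*$ minimize $W$, and take $p$ from Lemma~\ref{lem-smooth} with
$\eps=1/(2+W(O_*))$. By Jensen's inequality,
\[
\int e^{-W(O)}dO\ge\eps^C\int e^{-W(OO_*)}p(O)\,dO
\ge\eps^Ce^{-(1+\eps)W(O_*)}\ge\eps^Ce^{-1}e^{-W(O_*)}.\qedhere
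\]
\end{proof}

\subsection{On cutting and gluing}

Let $I=[u,v]\subset[0,n]$ have integer endpoints, and write $|I|=v-u$. The {\it piece}
$I$ consists of the steps and monomers with index in $(u,v]$. Its displacement is
$S_I=S(v)-S(u)$, and $H_I$ is the sum \eqref{energy} restricted to its monomers. For an
event $A$ depending on its steps, we set
\[
Z_I(A)=\E\big[e^{-\beta H_I}\ind_A\big],\qquad Z_I=\E\big[e^{-\beta H_I}\big],
\qquad P_I(A)=Z_I(A)/Z_I.
\]
Suppose that $I$ is cut into consecutive pieces $I_1,\dots,I_k$, and that $A_j$ depends
on the steps of $I_j$. Discarding the mutual energies gives
\begin{equation}\label{split}
Z_I(A_1\cap\dots\cap A_k)\le Z_{I_1}(A_1)\cdots Z_{I_k}(A_k).
\end{equation}

To reverse \eqref{split}, we measure how crowded a piece is. Let $q_I(x,r)$ be the
charge of the piece $I$ in the closed ball of center $x$ and radius $r$, and
\[
\Phi_I=\max\Big(1,\ \sup_{x\in\R^d,\,r\ge1}\frac{q_I(x,r)^2}{r^\alpha}\Big).
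\]
Let $G(m)$ be the least $g$ such that $P_I(\Phi_I\le g)\ge1/2$ for all $I\subset[0,n]$
with $|I|\le m$. It is non-decreasing in $m$, and $1\le G(m)\le m^2$ for $m\ge1$.

Consider adjacent pieces $I=[u,t]$ and $J=[t,v]$, and rotate all steps of $J$ by $O$.
This is the pivot move \cite{MS}. It preserves $\P$, $H_J$, $\Phi_J$ and $|S_J|$. Let
$W(O)$ be $\beta$ times the mutual energy of the two pieces after the move. It has the
form required in Corollary~\ref{cor-hinge}. By \eqref{sphere},
\begin{equation}\label{mutual}
\min W\le\int W(O)\,dO
\le C\sum_{r=1,2,4,\dots}\frac{q_I(S(t),r)\,q_J(S(t),r)}{r^\alpha}
\le C\log(n)\sqrt{\Phi_I\Phi_J},
\end{equation}
because each term of the sum is at most $\min(\sqrt{\Phi_I\Phi_J},n^2/r^\alpha)$.

\begin{lemma}\label{lem-glue}
For adjacent pieces $I,J$,
\begin{equation}\label{glue2}
Z_{I\cup J}\ge Z_IZ_J\exp\Big(-C\log(n)\sqrt{G(|I|)G(|J|)}\Big).
\end{equation}
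Let $I,J,I'$ be consecutive pieces whose union $M$ has length at most $N$. For
$\rho,\phi\ge1$,
\begin{equation}\label{glue3}
\begin{split}
Z_M(|S_M|\ge\rho)\ge{}& Z_I\,Z_J\big(|S_J|\ge\rho,\ \Phi_J\le\phi\big)\,Z_{I'}\\
&\times\exp\Big(-C\log(n)\sqrt{\phi\,G(N)}-CN^2\rho^{-\alpha}\Big).
\end{split}
\end{equation}
\end{lemma}

\begin{proof}
For \eqref{glue2}, restrict to $\Phi_I\le G(|I|)$ and $\Phi_J\le G(|J|)$, which loses
at most a factor $4$ in $Z_IZ_J$. Then average over the rotation of $J$, and use
Jensen's inequality and \eqref{mutual}.

For \eqref{glue3}, restrict to $\Phi_I,\Phi_{I'}\le G(N)$ and to the stated event for
$J$. Apply independent Haar rotations to the three pieces. The mean mutual energy of
$J$ with either neighbor is bounded by \eqref{mutual}. The vector joining a monomer of
$I$ to one of $I'$ has the form $x+OS_J$, where $O$ is the rotation of $J$ and $x$ is
independent of $O$. By \eqref{sphere}, the mean mutual energy of $I$ and $I'$ is thus at
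most $CN^2\rho^{-\alpha}$.

With probability at least $1/4$, the rotated displacements of $I$ and $I'$ both have a
non-negative scalar product with that of $J$. In this case $|S_M|\ge\rho$. Conditioning
on this event multiplies the mean energies by at most $4$, and Jensen's inequality
concludes.
\end{proof}

Conversely, a piece which is cheap to cut is not crowded. For $I=[u,v]$, set
\[
\Gamma_I=\max_{u\le t\le v}\ \log\frac{Z_{[u,t]}Z_{[t,v]}}{Z_I}.
\]

\begin{lemma}\label{lem-crowd}
We have
\begin{gather}
G(m)\le C\Big(\log n+\max_{|I|\le m}\Gamma_I\Big),\label{GGamma}\\
P_I(\Phi_I>\phi)\le e^{-c\phi}\qquad\text{for }\ \phi\ge C\log(n)\,G(|I|).\label{crowd}
\end{gather}
\end{lemma}

\begin{proof}
Suppose $\Phi_I>\phi\ge16$. Some ball of radius $r\ge1$ holds a charge $q$ with
$q^2>\phi r^\alpha$, and in particular $q>4$. Let $t$ be the first time at which half of
this charge has been laid. The charge laid later is at least $q/2-1\ge q/4$. So the
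mutual energy of $[u,t]$ and $[t,v]$ is at least $q^2(2r)^{-\alpha}/8\ge c\phi$. Summing
over $t$, we get
\[
P_I(\Phi_I>\phi)\le n\exp(\Gamma_I-c\phi).
\]
This gives \eqref{GGamma}. It also gives \eqref{crowd}, since
$\Gamma_I\le C\log(n)G(|I|)$ by \eqref{glue2}.
\end{proof}

If all steps of $I$ have first coordinate at least $c$, then $H_I\le C|I|$. For $c$ small
this event has probability at least $c^{|I|}$. Hence $e^{-C|I|}\le Z_I\le1$, and
\eqref{GGamma} yields the rough bound
\begin{equation}\label{rough}
G(m)\preceq m\qquad(1\le m\le n).
\end{equation}

\subsection{On unfolding the chain}

By \eqref{glue3}, a short piece with a large displacement keeps its two neighbors
apart. We build such a piece by the unfolding of Hammersley and Welsh \cite{HW}, which
can only lower the energy.

Given real numbers $x(t)$, we call $[s,s']$ a {\it bridge} if $x(t)$ lies between $x(s)$
and $x(s')$ for all $t\in[s,s']$. Its {\it height} is $|x(s')-x(s)|$.

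\begin{lemma}\label{lem-bridge}
Let $K\ge1$ be an integer and $w>0$. Suppose that a finite sequence $x(t)$ oscillates
by at least $w$ on each of $K'\ge K/(2d)$ disjoint intervals. Then there are times
$t_0<\dots<t_k$, with $1\le k\le K$, such that the intervals $[t_{j-1},t_j]$ are bridges,
go alternately up and down, and have total height at least $Kw/(4d)$.
\end{lemma}

\begin{proof}
Among all increasing sequences of times, of any length, choose one that maximizes
\[
\sum_{j=1}^k\Big(|x(t_j)-x(t_{j-1})|-\frac w4\Big).
\]
Taking two suitable times in each of the $K'$ intervals shows that the maximum is at
least $K'w/2\ge Kw/(4d)$.

The increments alternate strictly in sign, since otherwise deleting a time gains $w/4$.
Each interval is a bridge, since otherwise we gain by moving one of its endpoints to an
interior time where $x$ is more extreme. Each height $h$ is at least $w/4$. Indeed,
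deleting the first or the last bridge changes the sum by $w/4-h$, and deleting both
endpoints of another bridge changes it by at least $w/2-2h$.

If $k\le K$ we are done. Otherwise, we keep the first $K$ bridges.
\end{proof}

For $0\le a\le1$, we call $\mathcal H(a)$ the statement that $G(m)\preceq m^a$ for
$1\le m\le n$.

\begin{lemma}\label{lem-stretch}
Assume $\mathcal H(a)$ and fix $\eps>0$. Let $I\subset[0,n]$ have length $Km$, with
integers $K\ge1$ and $m\ge n^\eps$. There are an interval $J\subset I$ and numbers
$\rho,\phi\ge1$ such that
\[
\rho\succeq Km^{(2-a)/\alpha},\qquad \phi\preceq K+(Km)^a,\qquad
P_J\big(|S_J|\ge\rho,\ \Phi_J\le\phi\big)\ge e^{-\phi}.
\]
\end{lemma}

\begin{proof}
{\it a) Most blocks are spread out.}
Cut $I$ into blocks $I_1,\dots,I_K$ of length $m$. Glue them back by \eqref{glue2}, first
in pairs, then in groups of four, and so on. Since $a\le1$,
\[
\log\frac{Z_{I_1}\cdots Z_{I_K}}{Z_I}
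\preceq\sum_{j\ge0:\ 2^j\le K}\frac K{2^j}\,(2^jm)^a\preceq Km^a.
\]
With $c$ as in \eqref{crowd}, we can therefore choose $\log n\le\psi\preceq m^a$ such that
the left side is at most $cK\psi/4$, and $P_{I_j}(\Phi_{I_j}>\psi)\le e^{-c\psi}$ for all
$j$. By \eqref{split}, the $P_I$-probability that at least $K/2$ blocks have
$\Phi_{I_j}>\psi$ is at most $2^Ke^{-cK\psi/4}\le1/2$.

By \eqref{charge}, the monomers of a block with $\Phi_{I_j}\le\psi$ have diameter at least
\[
\sqrt d\,w:=(\bar\eta^2m^2/\psi)^{1/\alpha}\succeq m^{(2-a)/\alpha},
\]
a quantity which tends to infinity. One of their coordinates then oscillates by at
least $w$. Thus, with probability at least $1/2$, some coordinate of $S$ satisfies on
$I$ the assumption of Lemma~\ref{lem-bridge}. Put $\rho=Kw/(4d)$.

{\it b) Extracting the bridges.}
There are at most $(Cn)^{K+1}$ choices for the coordinate, the times $t_0,\dots,t_k$ and
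the direction of the first bridge. For one deterministic choice, the event $A$ that the
conclusion of Lemma~\ref{lem-bridge} holds has $P_I(A)\ge e^{-CK\log n}$. This event
depends only on the steps of $J=[t_0,t_k]$. We cut $I$ at $t_0$ and $t_k$ by
\eqref{split}, and glue it back by \eqref{glue2}, to obtain
\[
P_J(A)\ge\exp\big(-C\log(n)(K+G(Km))\big).
\]

{\it c) Unfolding.}
Let $x$ be the chosen coordinate. Change its sign in every step of the downward
bridges, and call $\tilde x$ the new coordinate. This map preserves $\P$. On $A$, it
preserves distances within each bridge. If $i$ is in the $p$-th bridge and $j$ is in the
$p'$-th, with $p<p'$, then
\[
\tilde x(j)-\tilde x(i)=|x(t_p)-x(i)|+\sum_{p<l<p'}|x(t_l)-x(t_{l-1})|
+|x(j)-x(t_{p'-1})|\ge|x(j)-x(i)|.
\]
The other coordinates are unchanged. So no distance decreases, and $H_J$ does not
increase. The new displacement has norm at least $\rho$. Hence
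$P_J(|S_J|\ge\rho)\ge P_J(A)$. By \eqref{crowd}, the lemma follows with
$\phi=C'\log(n)(K+G(Km))$ and $C'$ large.
\end{proof}

\subsection{The cost of a cut}

\begin{proposition}\label{prop-cut}
We have $G(n)\preceq1$, and hence $\Gamma_I\preceq1$ for all $I\subset[0,n]$.
\end{proposition}

\begin{proof}
By \eqref{rough}, $\mathcal H(1)$ holds. Let $a$ be the infimum of the exponents for which
$\mathcal H$ holds. Then $\mathcal H(a)$ holds, by the definition of $\preceq$. Suppose
that $a>0$. Put $\kappa=a/2$. Since $a+\alpha-2>0$, we can choose $\delta\in(0,1/4]$ so
small that
\begin{equation}\label{exponents}
a-\kappa(a+\alpha-2)+\delta(2-a)\le a':=a(1-\delta).
\end{equation}
We show that $\mathcal H(a')$ holds, which is a contradiction.

Fix $\eps>0$. For $n^\eps\le N\le n$, let $K=\lfloor N^\kappa\rfloor$ and
$m=\lfloor N^{1-\kappa-\delta}\rfloor$. Then $m\ge n^{\eps/5}$ and $G(Km)\preceq N^{a'}$.
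The numbers given by Lemma~\ref{lem-stretch} satisfy
\begin{equation}\label{gain}
\phi\preceq N^{a'},\qquad
N^2\rho^{-\alpha}\preceq N^{2-\alpha\kappa-(2-a)(1-\kappa-\delta)}\le N^{a'},
\end{equation}
the last inequality being \eqref{exponents}. We claim that for $u\le t\le v$ with
$v-u\le N$,
\begin{equation}\label{claim}
\log\frac{Z_{[u,t]}Z_{[t,v]}}{Z_{[u,v]}}\preceq\sqrt{G(N)N^{a'}}+N^{a'}.
\end{equation}
If $v-t<Km$, this follows from \eqref{glue2}. Otherwise, Lemma~\ref{lem-stretch} provides
$J=[s,s']\subset[t,t+Km]$. By \eqref{split} and \eqref{glue2},
\[
Z_{[u,t]}Z_{[t,v]}\le Z_{[u,t]}Z_{[t,s]}Z_JZ_{[s',v]}
\le Z_{[u,s]}Z_JZ_{[s',v]}\ e^{C\log(n)\sqrt{G(N)G(Km)}}.
\]
By Lemma~\ref{lem-stretch} and \eqref{glue3},
\[
Z_{[u,s]}Z_JZ_{[s',v]}\le Z_{[u,v]}
\exp\Big(\phi+C\log(n)\sqrt{\phi\,G(N)}+CN^2\rho^{-\alpha}\Big).
\]
In view of \eqref{gain}, this proves \eqref{claim}.

Now \eqref{GGamma} gives $G(N)\preceq\sqrt{G(N)N^{a'}}+N^{a'}$, that is
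$G(N)\preceq N^{a'}$. For $N<n^\eps$, we have $G(N)\le n^{2\eps}$. Since $\eps$ is arbitrary
and $a'$ does not depend on it, $\mathcal H(a')$ holds. Thus $a=0$. The bound on
$\Gamma_I$ follows from \eqref{glue2}.
\end{proof}

We record three consequences. There is $\omega_n=n^{o(1)}$ such that, for non-overlapping
pieces $J_1,\dots,J_k$ of $I$ and non-negative functions $F_j$ of the steps of $J_j$,
\begin{equation}\label{decouple}
E_I[F_1\cdots F_k]\le e^{k\omega_n}E_{J_1}[F_1]\cdots E_{J_k}[F_k].
\end{equation}
Indeed, at most $2k$ cuts isolate these pieces. Next, for fixed $\delta>0$,
\eqref{crowd} becomes
\begin{equation}\label{crowd2}
P_I(\Phi_I>\phi)\le e^{-c\phi}\qquad\text{for }\phi\ge n^\delta.
\end{equation}
Finally, let $T_r$ be the total length of the steps of $I$ that are longer than $r$. We
bound $e^{\lambda T_r/2}$ by $\prod_i(1+e^{\lambda|X(i)|/2}\ind\{|X(i)|>r\})$, expand the
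product, and apply \eqref{decouple} to single steps. For $r\ge n^\delta$, this gives
\begin{equation}\label{bigsteps}
E_I\big[e^{\lambda T_r/2}\big]\le\big(1+Ce^{\omega_n-\lambda r/2}\big)^n\le2.
\end{equation}

\section{Upper Bounds.}\label{sec-upper}

\subsection{Small sizes}

The second inequality of \eqref{allscales} says that $\Phi_{[0,n]}\le n^{2\eps}$, and so it
follows from \eqref{crowd2}. If $D_n\le n^\xi$, then
$\Phi_{[0,n]}\ge\bar\eta^2n^{2-\alpha\xi}$ by \eqref{charge}. Thus \eqref{crowd2} also gives
the upper bound in \eqref{fold}. It remains to rule out a large chain whose two ends
are close.

\begin{lemma}\label{lem-ends}
Fix $\eps>0$. If $I\subset[0,n]$ and $|I|\ge n^\eps$, then
$P_I\big(|S_I|\le n^{-\eps}|I|^{2/\alpha}\big)\le n^{-c}$.
\end{lemma}

\begin{proof}
Write $I=[u,v]$, $r=n^{-\eps/2}|I|^{2/\alpha}$ and $\phi=n^\delta$, with $\delta$ small
compared with $\eps$. For $u<t\le v$, let
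\[
B_t=\big\{\Phi_{[u,t]}\le\phi,\ \Phi_{[t,v]}\le\phi,\ |S(v)-S(t)|>r\big\}.
\]
On $\{\Phi_I\le\phi\}$, the charge within distance $r$ of $S(v)$ is at most
$\sqrt\phi\max(1,r)^{\alpha/2}=o(|I|)$. By \eqref{charge}, at least $\bar\eta|I|/2$ of the
events $B_t$ then occur.

The event $B_t$ is invariant under the pivot at $t$. We average over this pivot. By
Corollary~\ref{cor-hinge} and \eqref{mutual}, on $B_t$ its Gibbs density is at most
$(\phi\log n)^C$. So \eqref{cap} gives
\[
P_I\big(B_t,\ |S_I|\le n^{-\eps/2}r\big)\le(\phi\log n)^Cn^{-\eps(d-1)/2},
\]
which is a negative power of $n$ for $\delta$ small. We sum over $t$, divide by
$\bar\eta|I|/2$, and add the bound \eqref{crowd2}.
\end{proof}

\subsection{Large sizes}

Given $r>0$, we cut a piece $J=[u,v]$ into {\it $r$-beads} $[t_{j-1},t_j]$, $1\le j\le k$.
Here $t_0=u$, and $t_j$ is the first time $t\in(t_{j-1},v]$ with
$|S(t)-S(t_{j-1})|\ge r$, or $v$ if there is none. We stop when $t_k=v$. Every bead but
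possibly the last has a displacement of norm at least $r$. The next lemma says that
beads which are larger than the natural size of $J$ add up like the steps of a random
walk.

\begin{lemma}\label{lem-beads}
Fix $\delta>0$. Let $J\subset[0,n]$ with $|J|\ge1$, let $r\ge n^\delta|J|^{2/\alpha}$, and
let $k$ be the number of $r$-beads of $J$. Then
\[
P_J\big(|S_J|\ge n^\delta r\sqrt k\big)\le\exp(-n^c).
\]
\end{lemma}

\begin{proof}
Call $A$ the event in the statement. Let $\phi=n^{\delta'}$, with $\delta'>0$ to be chosen.
Let $\mathcal G$ be the event that all steps have length at most $r$, and that every bead
has $\Phi\le\phi$. By \eqref{crowd2} and \eqref{bigsteps},
$P_J(\mathcal G^c)\le\exp(-n^c)$.

{\it a) Rotating the beads.}
Given rotations $O_1,O_2,\dots$, apply $O_1O_2\cdots O_j$ to the steps of the $j$-th
bead. This leaves the times $t_j$, the energy of each bead and the event $\mathcal G$
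unchanged. It also preserves $\P$: on the event that the $t_j$ take given values, it
rotates deterministic blocks of steps, and maps this event onto itself. We may therefore
average over independent Haar rotations $O_j$.

After the move, $\beta$ times the mutual energy of beads $j-1$ and $j$ is a function
$W_j(O_j)$ of $O_j$ alone. Set $W_1=0$, and let $U\ge0$ be $\beta$ times the energy between
non-adjacent beads. For fixed beads, let $\pi$ be the law under which $O_1,\dots,O_k$ are
independent, with densities proportional to $e^{-W_j}$. There is a weight $w\ge0$,
depending only on the beads, such that
\begin{equation}\label{disint}
Z_J(A\cap\mathcal G)=\E\big[\ind_{\mathcal G}\,w\,\pi(\ind_Ae^{-U})\big],\qquad
Z_J(\mathcal G)=\E\big[\ind_{\mathcal G}\,w\,\pi(e^{-U})\big].
\end{equation}
From now on we work on $\mathcal G$. By Corollary~\ref{cor-hinge} and \eqref{mutual}, each
$O_j$ has under $\pi$ a density at most $(\phi\log n)^C$. We choose $\delta'$ so that this
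is at most $B:=n^{\delta/4}$.

{\it b) Non-adjacent beads hardly interact.}
Let $i<i'$ be monomers in non-adjacent beads, and let $[t_{j-1},t_j]$ be a bead between
theirs. Its endpoints are at least $r$ apart. So $S(i')$ is at distance at least $r/2$
from $S(t_{j-1})$ or from $S(t_j)$. Changing $O_j$ alone rotates $S(i')$ about
$S(t_{j-1})$, and fixes $S(i)$. Integrating over $O_j$ first, we get from \eqref{sphere}
\[
\pi\Big(V\big(S(i')-S(i)\big)\,\ind\{|S(i')-S(t_{j-1})|\ge r/2\}\Big)\le CBr^{-\alpha}.
\]
The same bound holds for $S(t_j)$, using $O_{j+1}$. Summing over pairs, we find
$\pi(U)\le CB|J|^2r^{-\alpha}\le1$. Hence $\pi(e^{-U})\ge e^{-1}$.

{\it c) The chain of beads is diffusive.}
For unit vectors $e,e'$, \eqref{cap} shows that $\pi(|O_je-e'|\le c/B)\le1/2$. Since
$e'\cdot O_je=1-|O_je-e'|^2/2$, the mean matrix $M_j=\pi(O_j)$ satisfies
\[
\|M_j\|\le1-\gamma,\qquad\text{with }\gamma=cB^{-2}.
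\]
Let $Y_j$ be the displacement of the $j$-th bead before the move, so that $|Y_j|\le2r$.
After the move, $S_J=\sum_jO_1\cdots O_jY_j$. It has mean zero under $\pi$, because $O_1$
is Haar distributed. The $j$-th increment of the martingale
$\pi(S_J\,|\,O_1,\dots,O_j)$ is
\[
O_1\cdots O_{j-1}(O_j-M_j)\sum_{l=j}^kM_{j+1}\cdots M_l\,Y_l,
\]
and its norm is at most $4r/\gamma$. Azuma's inequality, applied to each coordinate,
gives
\[
\pi(A)\le2d\exp(-c\gamma^2n^{2\delta})\le2d\exp(-cn^\delta).
\]
Together with b) and \eqref{disint}, this yields
$P_J(A\cap\mathcal G)\le C\exp(-cn^\delta)$.
\end{proof}

\begin{proposition}\label{prop-holder}
Fix $\eps>0$. For every $I\subset[0,n]$,
\[
P_I\big(|S_J|>n^\eps|J|^\nu\text{ for some interval }J\subset I\big)\le\exp(-n^c).
\]
\end{proposition}

\begin{proof}
By \eqref{bigsteps}, we may assume that no step is longer than $n$. Let
$\nu'=\nu+\eps/2>1/2$, and let $J$ maximize $|S_J|/|J|^{\nu'}$ among the subintervals of
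$I$. On the event considered, this maximum exceeds $n^{\eps/2}$. Put
$r=\lceil n^{-\eps/4}|S_J|\rceil$. Then
\[
n^{\eps/4}|J|^{2/\alpha}\le r\le n^2,\qquad\text{and}\qquad|S_J|\ge n^{\eps/4}r/2.
\]
By maximality, an interval $J'$ with $|S_{J'}|\ge r$ satisfies
$|J'|^{\nu'}\ge n^{-\eps/4}|J|^{\nu'}$. So the number of $r$-beads of $J$ is
$k\le2n^{\eps/(4\nu')}$. Consequently,
\[
|S_J|\ge n^\delta r\sqrt k,\qquad\text{with }\delta=\frac\eps8\Big(1-\frac1{2\nu'}\Big)>0.
\]
For each of the at most $n^4$ possible values of $(J,r)$, Lemma~\ref{lem-beads} and
\eqref{decouple} bound the $P_I$-probability of this event by $\exp(\omega_n-n^c)$.
A union bound concludes.
\end{proof}

\noindent{\bf Proof of Theorem~\ref{theo-size}.}
Proposition~\ref{prop-holder} gives the first inequality of \eqref{allscales}, and in
particular $D_n\le n^{\nu+\eps}$ outside an event of probability $\exp(-n^c)$. Since
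$D_n\le n^2+T_n$, \eqref{bigsteps} and the Cauchy--Schwarz inequality show that this
event contributes $o(1)$ to the second moment. The lower bounds in \eqref{size} follow
from Lemma~\ref{lem-ends}.\qed

\subsection{Upper bound in \eqref{stretch}}

Let $\zeta=(\xi-\nu)/(1-\nu)$, and note that $\zeta<\xi$. For $0<\eps<\zeta$, put
$K=\lfloor n^{\zeta-\eps}\rfloor$ and $r=n^\xi/(18K)$. Cut the whole chain into $r$-beads.
The diameter of a bead is at most $2r$ plus the length of its last step. With $k$ beads,
we thus have $D_n\le3rk+T_r$. By \eqref{bigsteps}, the event $T_r\ge n^\xi/2$ has
probability at most $2\exp(-cn^\xi)$.

Outside this event, $D_n\ge n^\xi$ forces $k\ge3K$. Fewer than $K$ beads are longer than
$n/K$. So there are $K$ non-overlapping intervals $J$ with $|J|\le n/K$ and
\[
|S_J|\ge r\ge\frac1{18}\,n^{\eps(1-\nu)}(n/K)^\nu.
\]
We sum over these intervals, and use \eqref{decouple} and Proposition~\ref{prop-holder}.
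The probability is at most
\[
\big(n^2\exp(\omega_n-n^c)\big)^K\le e^{-K}.
\]
Since $\eps$ is arbitrary, the upper bound in \eqref{stretch} follows. It also applies
to $|S(n)|\le D_n$.

\section{Lower Bounds.}\label{sec-lower}

Here $\nu=2/\alpha$. We use two strategies, both based on blocks that keep their natural
size: (i) the blocks are unfolded along one axis, (ii) they are all turned back towards
the origin.

\subsection{The case $\nu<\xi<1$}

Let $\zeta$ be as above, and take $\eps>0$ with $\zeta+3\eps<1$. Put
$K=\lceil n^{\zeta+\eps}\rceil$ and $m=\lfloor n/K\rfloor$. By Proposition~\ref{prop-cut},
Lemma~\ref{lem-stretch} applies to $[0,Km]$ with $a=0$. It gives $J$, $\phi$ and $\rho$ with
\[
\phi\preceq K,\qquad\rho\succeq K^{1-\nu}n^\nu\ge n^{\xi+\eps(1-\nu)}.
\]
In particular $\rho\ge n^\xi$ and $n^2\rho^{-\alpha}\le1$. Let $I$ and $I'$ be the parts of
$[0,n]$ before and after $J$. Since $Z_IZ_JZ_{I'}\ge Z_n$, inequality \eqref{glue3} gives
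\[
-\log P_{n,\beta}\big(|S(n)|\ge n^\xi\big)\le\phi+C\log(n)\sqrt{\phi\,G(n)}+C
\preceq n^{\zeta+\eps}.
\]
This completes the proof of \eqref{stretch}, for $|S(n)|$ and for $D_n$.

\subsection{The case $0<\xi<\nu$}

Take $0<\eps<\xi/3$, and put $m=\lceil n^{(\xi-2\eps)/\nu}\rceil$ and $R=n^\xi/4$. Cut
$[0,n]$ into $K\le n/m$ blocks $I_j$, with lengths between $m$ and $2m$. Let $A_j$ be the
event that the $j$-th block, including its starting point, has diameter at most $R$, and
that
\[
|S_{I_j}|\ge n^{\xi-3\eps},\qquad\Phi_{I_j}\le n^\eps.
\]
This event is invariant under rotations. By Proposition~\ref{prop-holder},
Lemma~\ref{lem-ends} and \eqref{crowd2}, $P_{I_j}(A_j)\ge1/2$.

Fix blocks satisfying all the $A_j$, and rotate them one after the other. If a block
starts at $z$, we draw its rotation from the Haar measure, conditioned so that its
displacement $Y$ makes an angle at most $\pi/3$ with $-z$. When $z=0$, we use any fixed
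direction instead. The conditioning event has a probability $c_0>0$ which depends only
on $d$. We have
\[
|z+Y|^2\le|z|^2+|Y|^2-|z||Y|\le\max(|z|,|Y|)^2.
\]
So all blocks start within distance $R$ of the origin, and $D_n\le4R=n^\xi$.

We now bound the mean energy between blocks. Given the earlier rotations, two
consecutive rotations have a joint density at most $c_0^{-2}$. By \eqref{mutual}, each
pair of adjacent blocks contributes at most $Cn^\eps\log n$. Consider a monomer of
$I_{j+1}$ and a monomer preceding $I_j$. The vector joining them is $x+OS_{I_j}+O'y$, where
$O,O'$ are the rotations of $I_j,I_{j+1}$, and $x,y$ are determined by the blocks and the
earlier rotations. By \eqref{sphere}, this pair contributes at most
$Cn^{-\alpha(\xi-3\eps)}$.

Since $\prod_jZ_{I_j}\ge Z_n$, Jensen's inequality gives
\[
P_{n,\beta}(D_n\le n^\xi)\ge\Big(\frac{c_0}2\Big)^K
\exp\big(-CKn^\eps\log n-Cn^{2-\alpha\xi+3\alpha\eps}\big).
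\]
Finally, $K\le n^{(2-\alpha\xi)/2+\alpha\eps}$ and $2-\alpha\xi>0$. Letting $\eps$ go to zero
completes the proof of \eqref{fold}, and of Theorem~\ref{theo-tails}.

\section{Proof of Proposition~\ref{prop-coulomb}}\label{sec-coulomb}

\paragraph{Dimensions 4, 5 and 6.}
Here $\alpha=d-2\in[2,4]$, and Theorem~\ref{theo-size} applies.

\paragraph{Dimension 7 or more.}
Proposition~\ref{prop-holder} holds with $\nu=1/2$. It gives the upper bounds in
\eqref{size}, as in the proof of Theorem~\ref{theo-size}.

For the lower bounds we use the idea behind Earnshaw's theorem in electrostatics. Write
$S(i)=b(i)+\frac inS(n)$. Under $\P$, the Gaussian bridge $b$ is independent of $S(n)$.
Hence the law of $S(n)$ under $P_{n,\beta}$ has a density, with respect to its law under
$\P$, proportional to
\[
h(x)=\E\Big[\exp\Big(-\beta\sum_{i<j}\eta(i)\eta(j)\,
V\big(b(j)-b(i)+\tfrac{j-i}n\,x\big)\Big)\Big].
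\]
The function $V(x)=\min(1,|x|^{2-d})$ is continuous and superharmonic. So the argument of
the exponential is subharmonic in $x$, and so is $h$. Moreover, $h$ is radial, because the
law of $b$ is invariant under rotations. A radial subharmonic function on $\R^d$ is
non-decreasing in $|x|$. Therefore $|S(n)|$ is stochastically larger under $P_{n,\beta}$
than under $\P$, and
\[
P_{n,\beta}\big(|S(n)|\le n^{1/2-\eps}\big)\le\P\big(|S(n)|\le n^{1/2-\eps}\big)
\longrightarrow0.
\]
This gives the lower bounds in \eqref{size}.\qed

\begin{thebibliography}{99}

\bibitem{A} A. Asselah,
{\it Annealed lower tails for the energy of a polymer}. arXiv:0909.5291.

\bibitem{BHP} Q. Berger, F. den Hollander, J. Poisat,
{\it Annealed scaling for a charged polymer in dimensions two and higher}.
arXiv:1708.06707.

\bibitem{BMPY} J.-P. Bouchaud, M. M\'ezard, G. Parisi, J. S. Yedidia,
{\it Polymers with long-ranged self-repulsion: a variational approach}.
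J. Phys. A 24 (1991), L1025.

\bibitem{CHPP} F. Caravenna, F. den Hollander, N. P\'etr\'elis, J. Poisat,
{\it Annealed scaling for a charged polymer}. arXiv:1509.02204.

\bibitem{F} M. E. Fisher,
{\it Shape of a self-avoiding walk or polymer chain}.
J. Chem. Phys. 44 (1966), 616.

\bibitem{GPVB} P.-G. de Gennes, P. Pincus, R. M. Velasco, F. Brochard,
{\it Remarks on polyelectrolyte conformation}. J. Physique 37 (1976), 1461.

\bibitem{HW} J. M. Hammersley, D. J. A. Welsh,
{\it Further results on the rate of convergence to the connective constant of the
hypercubical lattice}. Quart. J. Math. Oxford 13 (1962), 108.

\bibitem{HKW} Y. Hu, D. Khoshnevisan, M. Wouts,
{\it Charged polymers in the attractive regime: a first order transition from Brownian
scaling to four points localization}. arXiv:1011.1452.

\bibitem{KK} Y. Kantor, M. Kardar,
{\it Polymers with random self-interactions}. Europhys. Lett. 14 (1991), 421.

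\bibitem{L} N. S. Landkof,
{\it Foundations of Modern Potential Theory}. Springer, 1972.

\bibitem{MS} N. Madras, A. D. Sokal,
{\it The pivot algorithm: a highly efficient Monte Carlo method for the self-avoiding
walk}. J. Stat. Phys. 50 (1988), 109.

\bibitem{MP} E. Marinari, G. Parisi,
{\it On polymers with long-range repulsive forces}. Europhys. Lett. 15 (1991), 721.

\bibitem{ML} C. Mueller, S. Li,
{\it On a remark of de Gennes concerning three-dimensional polyelectrolytes}.
arXiv:2604.08389.

\bibitem{PVG} P. Pfeuty, R. M. Velasco, P.-G. de Gennes,
{\it Conformation properties of one isolated polyelectrolyte chain in $D$ dimensions}.
J. Physique Lett. 38 (1977), L5.

\bibitem{Pi} P. Pincus,
{\it Excluded volume effects and stretched polymer chains}.
Macromolecules 9 (1976), 386.

\bibitem{Po} J. Poisat,
{\it Variational representation and estimates for the free energy of a quenched charged
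polymer model}. arXiv:2502.18964.

\end{thebibliography}

\end{document}
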